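\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HT}{\mathcal{H}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\Lb}{\underline{L}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Sharp H\"older regularity for quasilinear wave equations}
\author{Claude}
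\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a general quasilinear wave equation in $n\geq2$ space dimensions has a classical solution for all initial data in $C^{s}_{*}\times C^{s-1}_{*}$ with $s>(n+3)/2$, and that this solution loses at most $(n-1)/2$ derivatives. Both exponents are sharp, already for the flat linear equation. The result follows from local well-posedness, without loss of derivatives, in a Besov version of the Hardy space for Fourier integral operators $\HT^{\infty}_{FIO}(\Rn)$. In two dimensions the data need a quarter of a derivative less than in the Sobolev theory of Smith and Tataru.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Because waves can focus, the wave equation does not preserve $L^{p}$ regularity for $p\neq2$. By work of Peral \cite{Peral} and Miyachi \cite{Miyachi}, the flat equation loses exactly $2s(p):=(n-1)|\frac12-\frac1p|$ derivatives, and Seeger, Sogge and Stein \cite{SSS} extended this to smooth coefficients. For $p=\infty$ the loss is visible in the formulas of Poisson and Kirchhoff: data in the H\"older--Zygmund space $C^{s}_{*}\times C^{s-1}_{*}$ produce a solution in $C^{s-(n-1)/2}_{*}$, which is classical if $s>(n+3)/2$.

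A loss of derivatives is incompatible with iteration. This obstacle is removed by the Hardy spaces for Fourier integral operators $\HT^{p}_{FIO}(\Rn)$ of Smith \cite{Smith} and of Hassell, Portal and Rozendaal \cite{HPR}, on which smooth wave propagators are bounded. Rozendaal \cite{R1,R2} estimated rough pseudodifferential operators on these spaces, and Hassell and Rozendaal \cite{HR} used his estimates to obtain the sharp $L^{p}$ regularity, in a range of $p$, for linear equations with $C^{1,1}$ coefficients. See \cite{LRS} for $p=1$ and $p=\infty$, \cite{RS2} for local smoothing, \cite{FP} for Lipschitz coefficients of a special form, and \cite{RS1} for semilinear equations.

One of the main reasons to study rough coefficients, as is recalled in \cite{R1}, is that they arise from nonlinear equations. We consider the Cauchy problem
\begin{equation}\label{eq:main}
g^{\alpha\beta}(u,\p u)\p_{\alpha}\p_{\beta}u=F(u,\p u),\qquad (u,\p_{t}u)|_{t=0}=(u_{0},u_{1}),
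\end{equation}
on $\R\times\Rn$. Here $u$ may be vector-valued, $F$ and the real scalar functions $g^{\alpha\beta}=g^{\beta\alpha}$ are smooth, $g^{00}=-1$, and $(g^{ij})_{i,j=1}^{n}$ is positive definite. For a classical solution of \eqref{eq:main} the coefficients are merely $C^{1}$. This is a full derivative less than the general linear results above require.

Accordingly, the theory of \eqref{eq:main} has been based on $L^{2}$. The energy method \cite{HKM} gives classical solutions for data in $H^{s}\times H^{s-1}$, or in $C^{s}_{*}\times C^{s-1}_{*}$, if $s>(n+4)/2$. After work of Bahouri and Chemin \cite{BC}, Tataru \cite{Tataru}, and Klainerman and Rodnianski \cite{KR}, Smith and Tataru \cite{ST} constructed solutions, in general not classical, for data in $H^{s}\times H^{s-1}$ with $s>11/4$ if $n=2$, and with $s>(n+3)/2$ if $3\leq n\leq5$. See \cite{Wang} for another proof when $n=3$, and \cite{Lindblad,Ohlmann} for counterexamples at the corresponding endpoints when $n=3$ and $n=2$. Lower exponents are known for equations with a null structure \cite{AIT}.

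\subsection{Main results}
We show that, in H\"older spaces, \eqref{eq:main} behaves exactly as well as the flat linear equation.

\begin{theorem}\label{thm:intro}
Let $n\geq2$, $s>(n+3)/2$ and $(u_{0},u_{1})\in C^{s}_{*}(\Rn)\times C^{s-1}_{*}(\Rn)$. Then there is a $T>0$, depending on the data only through their norm, such that \eqref{eq:main} has a unique solution $u\in C^{2}_{b}([-T,T]\times\Rn)$. Moreover,
\[
(u,\p_{t}u)\in L^{\infty}\big([-T,T];C_{*}^{s-\frac{n-1}{2}}(\Rn)\times C_{*}^{s-1-\frac{n-1}{2}}(\Rn)\big).
\]
\end{theorem}

The loss cannot be reduced, and for $s<(n+3)/2$ there need not be a solution in $C^{2}_{b}$ (Remark \ref{rem:sharp}). Theorem \ref{thm:intro} lowers the threshold for classical solutions by half a derivative in every dimension. For $n=2$ it requires $s>5/2$, whereas \cite{ST} requires $s>11/4$ to produce any solution at all.

Theorem \ref{thm:intro} is a special case of Theorem \ref{thm:main}, which states that \eqref{eq:main} is well posed, with no loss, in a space $\B^{s}$ that satisfies
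\begin{equation}\label{eq:emb}
C^{s}_{*}(\Rn)\subseteq\B^{s}\subseteq C_{*}^{s-\frac{n-1}{2}}(\Rn).
\end{equation}
The only condition is again $s>(n+3)/2$, under which \eqref{eq:emb} embeds $\B^{s}$ into $C^{2}_{b}$. The space $\B^{s}$ is a Besov version of $\HT^{s-(n-1)/4,\infty}_{FIO}(\Rn)$, of the kind introduced in \cite{RS1}, and it is much larger than $C^{s}_{*}(\Rn)$. In fact, Theorem \ref{thm:main} admits data whose local Sobolev regularity is arbitrarily close to $(n+7)/4$ (Remark \ref{rem:data}). That is half a derivative below \cite{ST} for $n=2$ and $n=3$, and it is below the scaling exponent $n/2+1$ for $n\geq4$. We also obtain the sharp $L^{p}$ loss for linear waves on the resulting $C^{1+\veps}$ backgrounds (Corollary \ref{cor:Lp}).

\subsection{Overview of the proof}
At frequency $\la$, the norm of $\B^{s}$ measures averages over $(n-1)$-dimensional discs of radius $\la^{-1/2}$. We estimate such an average by letting the disc travel along a characteristic hypersurface, on which the equation becomes a transport equation. No parametrix is constructed. Three things are needed.

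First, characteristic hypersurfaces should have bounded curvature. This fails for general $C^{1+\veps}$ metrics. However, our metric solves a wave equation itself, and then a renormalized mean curvature satisfies a good transport equation. That observation is the basis of \cite{KR} and \cite{ST}, and we use it in H\"older norms.

Second, the coefficients of the transport equation should be multipliers of $\B^{s}$. In every dimension they turn out to miss this property by exactly one tangential derivative. For the renormalized mean curvature we recover the missing derivative by adding a viscosity of size $1/\la$ to the eikonal equation. The resulting hypersurface is not characteristic, but its defect is too small to be seen at frequency $\la$, while the diffusion smooths at precisely the scale $\la^{-1/2}$.

Third, all remaining terms are products of two waves. For these we freeze the coefficients on time intervals of length $\la^{-1/2}$, in the spirit of \cite{BC,Tataru}, and apply a normal form \cite{Shatah} to each pair of dyadic-parabolic sectors. The gain from the normal form balances the number of interacting sectors. Our sector count refines the angular localization in the proof of the main theorem of \cite{R1}.

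\subsection{Organization of this article}
Section \ref{sec:prelim} contains product and restriction estimates for $\B^{s}$. The hypersurfaces and the transport equation are treated in Section \ref{sec:null}, and products of waves in Section \ref{sec:products}. The main theorem is proved in Section \ref{sec:main}.

\subsection{Notation}
We fix $n\geq2$, set $d:=n-1$, and write $x=(x_{1},y)\in\R\times\R^{d}$. Greek indices run over $0,\ldots,n$, with $\p_{0}=\p_{t}$, the indices $i,j$ over $1,\ldots,n$, and $A,B$ over $2,\ldots,n$. Repeated indices are summed. The space-time gradient is $\p$, and $\nabla$ is the gradient in the spatial variables. The spectrum of a function is the support of its spatial Fourier transform. We write $C^{k}_{b}$ for the $C^{k}$ functions with bounded derivatives up to order $k$, and $B_{R}$ for the ball of radius $R$ around $0$ in $\R^{d}$. The frequencies $\la,\mu,\mu'$ range over $\{1,2,4,\ldots\}$. The relations $\lesssim$ and $\eqsim$ denote inequality and equivalence up to constants that never depend on frequencies or directions.

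\section{Preliminaries}\label{sec:prelim}

Throughout, we fix $\sigma>d/2$ and $\veps\in(0,1/2)$ with $\sigma\geq d/2+2\veps$. Note that $\sigma>1/2$.

\subsection{Besov spaces for Fourier integral operators}
Let $\varphi\in C^{\infty}_{c}(\Rn)$ be radial, with $\varphi(\xi)=1$ for $|\xi|\leq1$ and $\varphi(\xi)=0$ for $|\xi|\geq2$. For $R>0$ let $S_{R}:=\varphi(D/R)$. Set $P_{1}:=S_{1}$, and $P_{\mu}:=S_{\mu}-S_{\mu/2}$ for $\mu\geq2$. Then $\|f\|_{C^{s}_{*}}=\sup_{\mu}\mu^{s}\|P_{\mu}f\|_{\infty}$.

For $\mu\geq2$ let $\Theta_{\mu}\subseteq S^{n-1}$ be a maximal $\mu^{-1/2}$-separated set, and let $P_{\mu}=\sum_{\w\in\Theta_{\mu}}P_{\mu,\w}$ be the associated second dyadic decomposition \cite[Section IX.4]{Stein}. Let $\Theta_{1}$ consist of one direction $\w$, with $P_{1,\w}:=P_{1}$. We call the support $\Gamma_{\mu,\w}$ of the symbol of $P_{\mu,\w}$ a \emph{sector}. Each of its points is of the form $c\w+O(\mu^{1/2})$ with $c\in[\mu/2,2\mu]$. In coordinates where $\w$ is the first basis vector, the kernel of $P_{\mu,\w}$ is
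\begin{equation}\label{eq:kernel}
\mu^{(n+1)/2}K(\mu x_{1},\mu^{1/2}y),
\end{equation}
with $K$ in a bounded set of Schwartz functions.

\begin{definition}
For $f\in\mathcal{S}'(\Rn)$ and $s\in\R$, set
\[
\|f\|_{\mu}:=\max_{\w\in\Theta_{\mu}}\|P_{\mu,\w}f\|_{\infty}\quad\text{and}\quad\|f\|_{\B^{s}}:=\sup_{\mu}\mu^{s}\|f\|_{\mu}.
\]
The space $\B^{s}$ consists of those $f$ for which the latter quantity is finite.
\end{definition}

Since $\|f\|_{\mu}\lesssim\|P_{\mu}f\|_{\infty}\lesssim\mu^{d/2}\|f\|_{\mu}$, the embeddings \eqref{eq:emb} hold. Rotations change the norm by a bounded factor, and $\|f\|_{\B^{s+1}}\eqsim\|f\|_{\B^{s}}+\|\nabla f\|_{\B^{s}}$. Each dilation is bounded on $\B^{s}$, and
\begin{equation}\label{eq:dilation}
\|f(\rho\,\cdot)\|_{\B^{\sigma}}\lesssim\|f\|_{\B^{\sigma}}\qquad(0<\rho\leq1).
\end{equation}
Indeed, for $\mu\geq2$ the set $\rho^{-1}\Gamma_{\mu,\w}$ meets $O(\rho^{-d/2})$ sectors, all of frequency $\eqsim\mu/\rho$.

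\begin{lemma}\label{lem:sectors}
Let $\mu\leq\mu'$, $\w\in\Theta_{\la}$ and $\w_{1}\in\Theta_{\mu}$, and set
\[
\vartheta:=|\w\wedge\w_{1}|\quad\text{and}\quad\nu:=\la\mu\vartheta(\mu')^{-3/2}.
\]
Call $\w_{2}\in\Theta_{\mu'}$ a \emph{partner} of $\w_{1}$ if $\Gamma_{\mu,\w_{1}}+\Gamma_{\mu',\w_{2}}$ meets $\Gamma_{\la,\w}$. There are $O(1+\nu)$ partners, and none unless $\max(\la,\mu)\eqsim\mu'$. If $\nu$ exceeds a sufficiently large constant, then $|\w_{1}\wedge\w_{2}|\gtrsim\la\vartheta/\mu'$ for every partner.
\end{lemma}
\begin{proof}
A partner satisfies $c_{2}\w_{2}=c\w-c_{1}\w_{1}+O((\mu')^{1/2})$ with $c\eqsim\la$, $c_{1}\eqsim\mu$ and $c_{2}\eqsim\mu'$. Hence $\max(\la,\mu)\eqsim\mu'$, and $\w_{2}$ lies within $O((\mu')^{-1/2})$ of a fixed great circle through $\w$ and $\w_{1}$. Moreover,
\[
|\w_{1}\wedge\w_{2}|=\tfrac{c}{c_{2}}\vartheta+O((\mu')^{-1/2}),\qquad|\w\wedge\w_{2}|=\tfrac{c_{1}}{c_{2}}\vartheta+O((\mu')^{-1/2}).
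\]
Since $\min(\la,\mu)\vartheta/\mu'\eqsim\nu(\mu')^{-1/2}$, the distance from $\w_{2}$ to $\{\pm\w,\pm\w_{1}\}$ is $O((1+\nu)(\mu')^{-1/2})$. This gives the count. The last statement follows because $\la\vartheta/\mu'\geq\nu(\mu')^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:products}
Let $a,f,f',U\in C^{\infty}_{b}(\Rn)$, where $U$ may be vector-valued.
\begin{enumerate}
\item\label{it:p1} $\|ff'\|_{\B^{\sigma-1/2}}\lesssim\|f\|_{\B^{\sigma}}\|f'\|_{\B^{\sigma}}$ and $\|af\|_{\B^{\sigma}}\lesssim\|a\|_{\B^{\sigma+1}}\|f\|_{\B^{\sigma}}$.
\item\label{it:p2} $\|(a-S_{\sqrt{\la}}a)f\|_{\la}\lesssim\la^{\theta-\frac12-\sigma}\|a\|_{\B^{\sigma+1}}\|f\|_{\B^{\sigma-\theta}}$ for $\theta\in[0,1]$.
\item\label{it:p3} If $\Phi\in C^{\infty}_{b}$, then $\|\Phi(U)f\|_{\B^{\sigma}}\lesssim\|f\|_{\B^{\sigma}}$, with a constant that depends on $\Phi$ and on an upper bound for $\|\nabla U\|_{\B^{\sigma}}$.
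\end{enumerate}
\end{lemma}
\begin{proof}
For $\mu\leq\mu'$, Lemma \ref{lem:sectors} gives
\[
\|P_{\mu}f\,P_{\mu'}f'\|_{\la}\lesssim\big(1+\mu(\mu')^{-1/2}\big)\mu^{d/2}\|f\|_{\mu}\|f'\|_{\mu'},
\]
and the left-hand side vanishes unless $\max(\la,\mu)\eqsim\mu'$. Normalize the norms on the right in \eqref{it:p1} and \eqref{it:p2}. Whichever factor carries the lower frequency, the $(\mu,\mu')$ terms of the three products are then bounded by $\mu^{-2\veps}$ times $(\mu')^{\frac12-\sigma}$, $(\mu')^{-\sigma}$ and $(\mu')^{\theta-\frac12-\sigma}$, respectively. For the third product we used that, if $a$ carries the lower frequency, then $\mu\gtrsim\la^{1/2}$ and thus $\mu\gtrsim(\mu')^{1/2}$. Summing over $\mu$ and $\mu'\gtrsim\la$ proves \eqref{it:p1} and \eqref{it:p2}.

For \eqref{it:p3}, fix $\la$ and set $U':=S_{\sqrt{\la}}U$. Then $U-U'$ is $O(1)$ in $\B^{\sigma+1}$ and $O(\la^{-1/2})$ in $L^{\infty}$. Let $\|f\|_{\B^{\sigma}}=1$. By Taylor expansion around $U'$ and by \eqref{it:p1}, up to an error which is $O(\la^{-\sigma})$ in $L^{\infty}$, the function $\Phi(U)f$ is a finite sum of terms $af'$ with $\|f'\|_{\B^{\sigma}}\lesssim1$ and $\|\nabla^{k}a\|_{\infty}\lesssim\la^{k/2}$ for all $k\geq0$. Split $a$ into a part with frequencies $\lesssim\la^{1/2}$ and dyadic parts with frequencies $\eqsim N\la^{1/2}$, $N\geq2$. These are $O(N^{-k})$ for every $k$, where $N=1$ for the first part. If $N\ll\la^{1/2}$, then only $O(N^{d})$ sectors of $f'$, of frequency $\eqsim\la$, contribute to a given sector of frequency $\la$. If $N\gtrsim\la^{1/2}$ we use that $\|f'\|_{\infty}\lesssim1$. Hence $\|af'\|_{\la}\lesssim\la^{-\sigma}$.
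\end{proof}

\subsection{Restriction to hypersurfaces}
From here on $\la$ is a large frequency, and
\[
\ka:=\la^{1/2},\qquad r:=\tfrac n2-1+\veps>0.
\]
For a function $f$ on $\R^{d}$, $z\in\R^{d}$ and $\rho>0$, set
\[
f_{z}(y):=f(z+y/\ka),\qquad\|f\|_{\E^{\rho}}:=\|f\|_{\infty}+\sup_{z}\|f_{z}\|_{H^{\rho}(B_{1})}.
\]
The space $H^{\rho}\cap L^{\infty}$ is an algebra which is stable under composition with smooth functions \cite[Section 2.8]{BCD}. The same then holds for $\E^{\rho}$, uniformly in $\la$. We will also use that
\begin{equation}\label{eq:moser}
\|b\nabla f\|_{H^{r-1}}\lesssim\|b\|_{H^{r}\cap L^{\infty}}\|f\|_{H^{r+1}\cap L^{\infty}},
\end{equation}
which is trivial for $r\leq1$ and follows from Bony's decomposition for $r>1$.

For a continuous function $F$ on $\Rn$, let $\|F\|_{\E^{\rho}}$ be the supremum of the $\E^{\rho}$ norms of its restrictions to all hyperplanes. Let $\|F\|_{E}$ be the supremum of its $L^{2}$ means over all $d$-dimensional discs of radius $1/\ka$. Both norms are translation invariant. If $F$ has frequencies $\lesssim R$, where $R\geq\ka$, then Bernstein's inequality yields
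\begin{equation}\label{eq:bernstein}
\|F\|_{\E^{r}}\lesssim\|F\|_{\infty}+(R/\ka)^{r}\|F\|_{E}.
\end{equation}

\begin{lemma}\label{lem:planes}
Let $\|f\|_{\B^{\sigma}}\leq1$. Then $\|P_{\mu}f\|_{E}\lesssim\mu^{-\veps}(\min(\mu,\la)/\ka)^{-r}$ for $\mu\geq\ka$, and $\|S_{\mu}f\|_{\E^{r}}\lesssim1$ for $\mu\leq\la$.
\end{lemma}
\begin{proof}
The second statement follows from the first and \eqref{eq:bernstein}. Let $\nu:=\min(\mu,\la)/\ka$, so that $1\leq\nu\leq\mu^{1/2}$ and $\mu/\nu\geq\ka$. Fix a hyperplane with unit normal $\w_{0}$, identify it with $\R^{d}$, and fix a point $z$ in it. Let $\beta$ be a Schwartz function on $\R^{d}$ with spectrum in $B_{1}$ and $\beta\geq1$ on $B_{2}$.

Divide $\Theta_{\mu}$ into caps of diameter $O(1/\nu)$ with $1/\nu$-separated centers $\w$, and let $f^{\w}$ be the sum of the $P_{\mu,\w'}f$ over the cap with center $\w$. Then $\|f^{\w}\|_{\infty}\lesssim(\mu^{1/2}/\nu)^{d}\|f\|_{\mu}$. For dyadic $N\lesssim\nu$, let $f^{N}$ be the sum of the $O(N^{d})$ functions $f^{\w}$ with $1+\nu|\w\wedge\w_{0}|\in[N,2N)$. The spectrum of $\beta f^{\w}_{z}$, dilated by $\ka$, lies within $O(\mu/\nu)$ of the projection onto $\w_{0}^{\perp}$ of the segment $[\mu/2,2\mu]\w$. If $N$ is large and this set contains a given point $\xi$, then $\w$ lies within $O(1/\nu)$ of the plane spanned by $\w_{0}$ and $\xi$, and within $O(N/\nu)$ of $\pm\w_{0}$. So the spectra overlap at most $O(N)$ times, and Plancherel's theorem gives
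\begin{equation}\label{eq:rings}
\|\beta f^{N}_{z}\|_{L^{2}(\R^{d})}\lesssim N^{n/2}(\mu^{1/2}/\nu)^{d}\|f\|_{\mu}.
\end{equation}
Summing over $N$, we find $\|P_{\mu}f\|_{E}\lesssim\nu^{1-n/2}\mu^{-2\veps}\leq\nu^{-r}\mu^{-\veps}$.
\end{proof}

Given $\psi:\R^{d}\to\R$, we write $F^{\flat}(y):=F(\psi(y),y)$. For a weight $w\geq1$ on $\Rn$ we set $\|F\|_{L^{\infty}_{w}}:=\|F/w\|_{\infty}$ and $\|F\|_{\B^{0}_{w}}:=\sup_{\mu,\w}\|P_{\mu,\w}F\|_{L^{\infty}_{w}}\leq\|F\|_{\B^{0}}$.

\begin{lemma}\label{lem:graphs}
Suppose that $\|\nabla\psi\|_{\infty}+\|\nabla^{2}\psi\|_{\E^{r}}\leq1$, and let $F\in L^{\infty}(\Rn)$. If $F$ has frequencies $\lesssim\la$, then $\|F^{\flat}\|_{\E^{r}}\lesssim\|F\|_{\E^{r}}$. If $F$ has frequencies $\eqsim\la$ and $\chi$ is supported in $z+B_{1/\ka}$, then
\begin{equation}\label{eq:pairing}
\ka^{d}\Big|\int\chi F^{\flat}\ud y\Big|\lesssim\min\big(\|\chi\|_{\E^{r+1}},\ka\|\chi\|_{\E^{r}}\big)\|F\|_{\B^{0}_{w}},
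\end{equation}
where $w(x):=1+\ka|x-(\psi(z),z)|$.
\end{lemma}
\begin{proof}
Let $\psi_{0}$ be the first order Taylor polynomial of $\psi$ at $z$, and $\phi:=\la(\psi-\psi_{0})$. Since $\nabla^{2}(\phi_{z})=(\nabla^{2}\psi)_{z}$, the function $\phi_{z}$ is bounded in $(H^{r+2}\cap L^{\infty})(B_{2})$. Let $\Upsilon$ be a Schwartz function on $\R$ whose Fourier transform equals $1$ on a large interval. Then
\[
F^{\flat}(y)=\int_{\R}\Upsilon(\phi(y)-c)\,F(\psi_{0}(y)+c/\la,y)\ud c,
\]
and the norm of $\Upsilon(\phi_{z}-c)$ in $(H^{r+1}\cap L^{\infty})(B_{2})$ decays rapidly in $c$. This proves the first statement, and it reduces the second to the case of a hyperplane.

In that case we apply \eqref{eq:rings} to $F$, with $\mu\eqsim\la$ and $\nu\eqsim\ka$. Since $\beta$ decays rapidly, the same proof gives $\|\beta F^{N}_{z}\|_{L^{2}}\lesssim N^{n/2}\|F\|_{\B^{0}_{w}}$. On the spectrum of $\beta F^{N}_{z}$ one has $1+|\xi|\eqsim N$. Hence
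\[
\Big|\int(\chi_{z}/\beta)\,\beta F^{N}_{z}\ud y\Big|\lesssim N^{\frac n2-\rho}\|\chi\|_{\E^{\rho}}\|F\|_{\B^{0}_{w}}.
\]
Now take $\rho=r+1$ or $\rho=r$, and sum over $N\lesssim\ka$.
\end{proof}

\subsection{Smooth solutions}\label{subsec:smooth}
Let $\G$ be the convex set of real symmetric matrices $(g^{\alpha\beta})$ such that $g^{00}=-1$ and $(g^{ij})$ is positive definite. We will work with the differentiated form
\begin{equation}\label{eq:U}
\Box_{g}U:=g^{\alpha\beta}(U)\p_{\alpha}\p_{\beta}U=Q(U)(\p U,\p U)
\end{equation}
of \eqref{eq:main}. Here $Q(U)$ is a vector-valued quadratic form, $g,Q\in C^{\infty}_{b}$, and $g$ takes values in a compact subset of $\G$. Implicit constants may depend on $g$ and $Q$. Until the end of Section \ref{sec:products}, $U\in C^{\infty}_{b}([0,T]\times\Rn)$ is a solution of \eqref{eq:U} with $T\leq1$ and
\begin{equation}\label{eq:small}
\sup_{0\leq t\leq T}\|\p U(t)\|_{\B^{\sigma}}\leq\eta,
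\end{equation}
where $\eta>0$ is sufficiently small. A \emph{wave} is a component of $U$ or an entry of $g(U)$.

\begin{lemma}\label{lem:waves}
Every wave $v$ satisfies, uniformly in $t$,
\[
\|\p v\|_{\B^{\sigma}}\lesssim\eta\quad\text{and}\quad\|\Box_{g}P_{\mu,\w}v\|_{\infty}\lesssim\eta\mu^{\frac12-\sigma}.
\]
Moreover, $\Box_{g}v$ is a finite sum of products $ff'$ with $\|f\|_{\B^{\sigma}}+\|f'\|_{\B^{\sigma}}\lesssim\eta$.
\end{lemma}
\begin{proof}
The first and last statements follow from the chain rule, \eqref{eq:U} and Lemma \ref{lem:products}\eqref{it:p3}. Thus $\|\Box_{g}v\|_{\mu}\lesssim\eta\mu^{\frac12-\sigma}$. Since $g^{00}$ is constant, it remains to bound $[P_{\mu,\w},a]f$, where $a$ is an entry of $g(U)$ and $f$ is a component of $\nabla\p v$. We have $\|a\|_{\B^{\sigma+1}}\lesssim1$ and $\|f\|_{\B^{\sigma-1}}\lesssim\eta$. Let $a':=S_{\sqrt{\mu}}a$. Only $O(1)$ sectors of $f$ contribute to $[P_{\mu,\w},a']f$, and the kernel \eqref{eq:kernel} has first moment $O(\mu^{-1/2})$. So this term is $O(\eta\mu^{\frac12-\sigma})$. The same bound holds for $(a-a')P_{\mu,\w}f$, because $|a-a'|\lesssim\mu^{-1/2}$, and for $P_{\mu,\w}((a-a')f)$, by Lemma \ref{lem:products}\eqref{it:p2}.
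\end{proof}

Next we smooth the coefficients, but only slightly. Let $\Lambda\eqsim\la^{1-\veps/4}$ be dyadic, so that $\ka\ll\Lambda\ll\la$, and set
\[
G:=S_{\Lambda}(g(U)),\qquad\Box:=G^{\alpha\beta}\p_{\alpha}\p_{\beta}.
\]
Since $|G-g(U)|\lesssim\eta/\Lambda$, the matrix $G$ takes values in a compact subset of $\G$.

\begin{lemma}\label{lem:G}
The functions $\p G$, $\la^{-1}\nabla\p G$ and $\Box G$ have frequencies $\lesssim\Lambda$, and they are $O(\eta)$ in $C^{\veps}_{*}(\Rn)\cap\E^{r}$, uniformly in $t$.
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:planes} and \ref{lem:waves}, we only have to consider $\Box G$. Write $S:=S_{\Lambda}$ and let $v$ be an entry of $g(U)$. Then $\Box Sv$ is the sum of $S\Box_{g}v$ and of terms
\[
C(a,f):=Sa\cdot S\nabla f-S(a\nabla f),
\]
with $a$ an entry of $g(U)$ and $f$ a component of $\p v$.

Let $ff'$ be one of the products in Lemma \ref{lem:waves}. It is $O(\eta)$ in $C^{\veps}_{*}$. By Lemma \ref{lem:planes}, $\|S_{\la}f\,S_{\la}f'\|_{\E^{r}}\lesssim\eta$ and $\|ff'-S_{\la}f\,S_{\la}f'\|_{E}\lesssim\eta\ka^{-r}$. So $\|S(ff')\|_{\E^{r}}\lesssim\eta$, by \eqref{eq:bernstein}.

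Next, let $S':=S_{\Lambda/4}$, and let $\|\cdot\|$ be either $\|\cdot\|_{\infty}$ or $\|\cdot\|_{E}$. Then $C(S'a,S'f)=0$ and
\[
\|C(a-S'a,S'f)\|\lesssim\Lambda\|f\|_{\infty}\|a-S'a\|,\quad\|C(a,f-S'f)\|\lesssim\|\nabla a\|_{\infty}\|f-S'f\|.
\]
The last bound follows from the identity $C(a,f)=(Sa-a)\nabla Sf+[a,\nabla S]f+S(f\nabla a)$, by estimating the kernels. By Lemma \ref{lem:planes} we thus have $\|C(a,f)\|_{\infty}\lesssim\eta\Lambda^{-\veps}$ and $\|C(a,f)\|_{E}\lesssim\eta(\Lambda/\ka)^{-r}$. This suffices, since $C(a,f)$ has frequencies $\lesssim\Lambda$.
\end{proof}

\section{Almost characteristic hypersurfaces}\label{sec:null}

\subsection{Null frames}
Let $g\in\G$ and $q\in\R^{d}$, and write $\xi:=(1,-q)$. The covector $\zeta:=(-H,1,-q)$ is null for $g$ precisely if
\[
H=H(g,q)=-g^{0i}\xi_{i}\pm\big((g^{0i}\xi_{i})^{2}+g^{ij}\xi_{i}\xi_{j}\big)^{1/2}.
\]
Fix one of the two signs and set $\ell^{\alpha}:=g^{\alpha\beta}\zeta_{\beta}$. Then $\ell^{0}=H+g^{0i}\xi_{i}\neq0$. Since $\zeta(\ell)=0$, we can write
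\[
L:=\ell/\ell^{0}=\p_{t}+H\p_{1}+k^{A}X_{A},\qquad X_{A}:=\p_{A}+q_{A}\p_{1}.
\]
Expand the tensor $g$ in the basis $L,X_{2},\ldots,X_{n},\p_{1}$. The dual basis element of $\p_{1}$ is $\zeta$, and $g\zeta=\ell^{0}L$. So the only term that involves $\p_{1}$ is a nonzero multiple of the symmetric product of $L$ and $\p_{1}$. Hence there are a vector $\Lb$, independent of $L$ and the $X_{A}$, and a symmetric matrix $h$ such that
\begin{equation}\label{eq:frame}
g^{\alpha\beta}=\tfrac12(L^{\alpha}\Lb^{\beta}+\Lb^{\alpha}L^{\beta})+h^{AB}X_{A}^{\alpha}X_{B}^{\beta}.
\end{equation}
The matrix $h$ is positive definite, because $g$ is Lorentzian. All these quantities are smooth functions of $(g,q)$. By differentiating the identity $g(\zeta,\zeta)=0$ once and twice with respect to $q$, and using \eqref{eq:frame}, one finds that
\begin{equation}\label{eq:Hq}
k^{A}=-\p_{q_{A}}H\quad\text{and}\quad h^{AB}=\ell^{0}\p_{q_{A}}\p_{q_{B}}H.
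\end{equation}

\subsection{A viscous eikonal equation}
Consider a hypersurface $x_{1}=\psi(t,y)$, and write $F^{\flat}(t,y):=F(t,\psi(t,y),y)$. From now on the frame is evaluated at
\[
W:=(G^{\flat},\nabla\psi),
\]
and $\Phi(W)$ denotes an unspecified smooth function of $W$. Set $\mathcal{D}:=\p_{t}+k^{A}\p_{A}$ and $\Delta_{h}:=h^{AB}\p_{A}\p_{B}$, and let $H_{g}$ be the derivative of $H$ in its first argument. We define $\psi$ by
\begin{equation}\label{eq:eikonal}
\p_{t}\psi=H(W)+\la^{-1}e,\qquad e:=\Delta_{h}\psi+H_{g}\cdot\Lb^{\alpha}(\p_{\alpha}G)^{\flat},\qquad\psi(0,\cdot)=0.
\end{equation}
A \emph{ray} is a solution of $\dot\gamma(t)=k(W(t,\gamma(t)))$. With the convention that $\p_{1}$ annihilates functions of $(t,y)$, the chain rule reads
\begin{equation}\label{eq:chain}
(\p_{\alpha}F)^{\flat}=\p_{\alpha}F^{\flat}+(\zeta_{\alpha}-\la^{-1}e\,\delta^{0}_{\alpha})(\p_{1}F)^{\flat}.
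\end{equation}
From this, and by differentiating \eqref{eq:eikonal} and using \eqref{eq:Hq}, we obtain
\begin{equation}\label{eq:DW}
\mathcal{D}F^{\flat}=L^{\alpha}(\p_{\alpha}F)^{\flat}+\la^{-1}e(\p_{1}F)^{\flat},\qquad\mathcal{D}\p_{A}\psi=H_{g}\cdot\p_{A}G^{\flat}+\la^{-1}\p_{A}e.
\end{equation}

\begin{proposition}\label{prop:surface}
Equation \eqref{eq:eikonal} has a solution $\psi\in C^{\infty}_{b}([0,T]\times\R^{d})$, and
\begin{equation}\label{eq:surface1}
\sup_{t}\big(\|\nabla\psi\|_{\infty}+\|\nabla^{2}\psi\|_{C^{\veps}_{*}\cap\E^{r}}+\|e\|_{\E^{r}}\big)+\la^{-1}\|\nabla e\|_{L^{1}_{t}L^{\infty}}\lesssim\eta.
\end{equation}
Moreover, for every ray $\gamma$ the function $\wt e(t,y):=e(t,\gamma(t)+y/\ka)$ satisfies
\begin{equation}\label{eq:surface2}
\|\wt e\|_{L^{2}_{t}H^{r+1}(B_{1})}\lesssim\eta.
\end{equation}
\end{proposition}
\begin{proof}
Equation \eqref{eq:eikonal} is quasilinear and parabolic, with smooth coefficients. By Schauder theory \cite[Chapter IV]{LSU} it has a local $C^{\infty}_{b}$ solution, which persists as long as $\nabla\psi$ is bounded in $C^{1+\veps}_{*}$. By continuity, it therefore suffices to prove \eqref{eq:surface1} and \eqref{eq:surface2} on an interval $[0,T']$ on which
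\[
\|\nabla\psi\|_{\infty}+\|\nabla^{2}\psi\|_{C^{\veps}_{*}\cap\E^{r}}\leq\eta^{1/2}.
\]
On such an interval, by Lemmas \ref{lem:graphs} and \ref{lem:G}, the functions $(\p G)^{\flat}$, $\la^{-1}(\p_{1}\p G)^{\flat}$ and $(\Box G)^{\flat}$ are $O(\eta)$ in $C^{\veps}_{*}\cap\E^{r}$. Hence $\nabla(\Phi(W))$ and $e$ are $O(\eta^{1/2})$ in this space. In particular, for all $t$ and $z$,
\begin{equation}\label{eq:freeze}
\big\|\big(\Phi(W)-\Phi(W(t,z))\big)_{z}\big\|_{(H^{r+1}\cap W^{1,\infty})(B_{3})}\lesssim\eta^{1/2}\ka^{-1}.
\end{equation}

\subsubsection{The equation for $e$}
Differentiating \eqref{eq:eikonal} twice gives
\[
h^{AB}\mathcal{D}\p_{A}\p_{B}\psi=\la^{-1}\Delta_{h}e+H_{g}\cdot\Delta_{h}G^{\flat}+h^{AB}H''(\p_{A}W,\p_{B}W).
\]
On the other hand, \eqref{eq:frame} and \eqref{eq:DW} show that
\[
\Delta_{h}G^{\flat}+\Lb^{\alpha}\mathcal{D}(\p_{\alpha}G)^{\flat}=(\Box G)^{\flat}+(\Delta_{h}\psi)(\p_{1}G)^{\flat}+\la^{-1}e\,\Lb^{\alpha}(\p_{1}\p_{\alpha}G)^{\flat}.
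\]
Apply $\mathcal{D}$ to the definition of $e$. Use these two identities, and use \eqref{eq:DW} when $\mathcal{D}$ falls on $h$ or on $H_{g}\Lb^{\alpha}$. The result is
\begin{equation}\label{eq:e}
\mathcal{D}e-\la^{-1}\Delta_{h}e=f+\la^{-1}b\cdot\nabla e.
\end{equation}
Here $b$ and $f-H_{g}\cdot(\Box G)^{\flat}$ are polynomials in $\nabla^{2}\psi$, $(\p G)^{\flat}$ and $\la^{-1}(\p_{1}\p G)^{\flat}$, with coefficients $\Phi(W)$ or $\la^{-1}\Phi(W)$, whose terms have degree at least one and two, respectively. Therefore
\[
\|f\|_{C^{\veps}_{*}\cap\E^{r}}+\|e(0)\|_{C^{\veps}_{*}\cap\E^{r}}\lesssim\eta,\qquad\|b\|_{C^{\veps}_{*}\cap\E^{r}}\lesssim\eta^{1/2}.
\]
Given a ray $\gamma$, let a tilde denote composition with $(t,y)\mapsto(t,\gamma(t)+y/\ka)$. Then
\begin{equation}\label{eq:etilde}
\p_{t}\wt e-\wt h^{AB}\p_{A}\p_{B}\wt e=\wt f+b'\cdot\nabla\wt e,\qquad b':=\ka^{-1}\wt b-\ka(\wt k-\dot\gamma).
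\end{equation}
By \eqref{eq:freeze}, $b'$ is $O(\eta^{1/2})$ in $(H^{r}\cap L^{\infty})(B_{3})$.

\subsubsection{H\"older bounds}
Since $\p_{t}\psi$ and $\nabla^{2}\psi$ are bounded, $\nabla\psi$ is uniformly $\frac12$-H\"older in time. So $\wt h$ is uniformly H\"older continuous in $(t,y)$. The interior $W^{2,1}_{p}$ estimate \cite[Section IV.10]{LSU}, for large $p$, applied to \eqref{eq:etilde} on parabolic cylinders of radius $t^{1/2}$, bounds $\nabla\wt e(t)$ in $C^{\veps}(B_{1})$ by a multiple of $t^{-(1+\veps)/2}(\sup|e|+\sup|f|)$. Since $\ka^{1+\veps}\leq\la$, this implies
\begin{equation}\label{eq:grade}
\la^{-1}\|\nabla e\|_{L^{1}_{t}C^{\veps}_{*}}\lesssim\sup|e|+\eta\lesssim\eta^{1/2}.
\end{equation}
Hence the right-hand side of \eqref{eq:e} is $O(\eta)$ in $L^{1}_{t}C^{\veps}_{*}$.

The evolution operators of $\mathcal{D}-\la^{-1}\Delta_{h}$ are contractions on $L^{\infty}$. They are also uniformly bounded on $W^{1,\infty}$, by the maximum principle: since $k$ and $h$ are uniformly Lipschitz in $y$, every solution $\phi$ of the homogeneous equation satisfies
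\[
(\mathcal{D}-\la^{-1}\Delta_{h})|\nabla\phi|^{2}\leq C|\nabla\phi|^{2}+\la^{-1}\big(C|\nabla\phi||\nabla^{2}\phi|-c|\nabla^{2}\phi|^{2}\big)\leq C'|\nabla\phi|^{2}.
\]
By interpolation they are uniformly bounded on $C^{\veps}_{*}$, and so $\|e\|_{C^{\veps}_{*}}\lesssim\eta$. This improves the bound in \eqref{eq:grade} to $O(\eta)$, and then \eqref{eq:DW} gives $\|\nabla\psi\|_{\infty}\lesssim\eta$. The elliptic Schauder estimate on unit balls now yields
\[
\|\nabla^{2}\psi\|_{C^{\veps}_{*}}\lesssim\|\Delta_{h}\psi\|_{C^{\veps}_{*}}+\|\nabla\psi\|_{\infty}\lesssim\eta.
\]

\subsubsection{Sobolev bounds}
Let $\mathcal{N}<\infty$ be the supremum over all rays of
\[
\|\wt e\|_{L^{\infty}_{t}H^{r}(B_{1})}+\|\wt e\|_{L^{2}_{t}H^{r+1}(B_{1})}.
\]
The flow of $k$ is uniformly bi-Lipschitz. So the tube of radius $3/\ka$ around a ray is covered by $O(1)$ tubes of radius $1/(2\ka)$ around other rays, and the corresponding norms on $B_{3}$ are $O(\mathcal{N})$. With $h_{0}(t):=\wt h(t,0)$, the Fourier transform shows that
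\[
\|\phi\|_{L^{\infty}_{t}H^{r}\cap L^{2}_{t}H^{r+1}}\lesssim\|\phi(0)\|_{H^{r}}+\|(\p_{t}-h_{0}^{AB}\p_{A}\p_{B})\phi\|_{L^{2}_{t}H^{r-1}}.
\]
We apply this to $\phi=\beta_{0}\wt e$, where $\beta_{0}\in C^{\infty}_{c}(B_{2})$ equals $1$ on $B_{1}$, and use \eqref{eq:etilde}. For $a:=\wt h^{AB}-h_{0}^{AB}$ we have
\[
a\,\p_{A}\p_{B}\wt e=\p_{A}\p_{B}(a\wt e)-\p_{A}(\wt e\,\p_{B}a)-\p_{A}a\,\p_{B}\wt e.
\]
By \eqref{eq:freeze} and \eqref{eq:moser}, this term and $b'\cdot\nabla\wt e$ contribute $O(\eta^{1/2}(\mathcal{N}+\eta))$. The commutator with $\beta_{0}$ is bounded by a multiple of $\|\wt e\|_{L^{2}_{t}H^{r}(B_{3})}$, which by interpolation is at most $\delta\mathcal{N}+C_{\delta}\eta$ for every $\delta>0$. Hence $\mathcal{N}\lesssim\eta$.

It follows that $\|\Delta_{h}\psi\|_{\E^{r}}\lesssim\eta$. Fix $t$ and $z$, and let $\phi_{z}$ be as in the proof of Lemma \ref{lem:graphs}. It is $O(\eta)$ in $L^{\infty}(B_{2})$. By \eqref{eq:freeze}, the function $h^{AB}(W(t,z))\p_{A}\p_{B}\phi_{z}$ is $O(\eta)$ in $H^{r}(B_{2})$. Interior elliptic regularity gives $\|\nabla^{2}\psi\|_{\E^{r}}\lesssim\eta$, as required.
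\end{proof}

\subsection{The transport equation}
Let $\gamma$ be the ray with $\gamma(0)=0$. The point $x(t):=(\psi(t,\gamma(t)),\gamma(t))$ moves with bounded speed, and we set $w_{t}(x):=1+\ka|x-x(t)|$. We call a function $c$ on $[0,T]$ \emph{admissible} if $\sup|c|+\int|\dot c|\lesssim1$. By \eqref{eq:DW} and \eqref{eq:surface1}, every function $\Phi(W(t,\gamma(t)))$ is admissible. This applies in particular to $\dot\gamma$.

Fix $\chi_{0}\in C^{\infty}_{c}(B_{1})$ with $\|\chi_{0}\|_{C^{n+3}}\leq1$. For a function $f$ of $(t,y)$, set
\[
\chi(t,y):=\chi_{0}(\ka(y-\gamma(t))),\qquad\lb f\rb(t):=\ka^{d}\int\chi(t,y)f(t,y)\ud y.
\]

\begin{proposition}\label{prop:transport}
Let $I=[t_{1},t_{2}]\subseteq[0,T]$, and let $V\in C^{\infty}_{b}(I\times\Rn)$ have frequencies $\eqsim\la$. Set $M:=\sup_{t\in I}\|\p V(t)\|_{\B^{0}_{w_{t}}}$ and
\[
K^{\alpha}:=(G^{\alpha\beta}\p_{\beta}V)^{\flat}+\ell^{\alpha}(\p_{1}V)^{\flat}.
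\]
Then
\[
\int_{I}\lb(\Box V)^{\flat}\rb\ud t=\lb K^{0}\rb(t_{2})-\lb K^{0}\rb(t_{1})+\sum\int_{I}c\,\lb(\p G\,\p V)^{\flat}\rb\ud t+O\big((|I|^{1/2}+\ka^{-1})M\big).
\]
Here the sum is over the components of $\p G$ and $\p V$, and each $c$ is admissible.
\end{proposition}
\begin{proof}
In this proof we write $G^{\alpha\beta}$ for $(G^{\alpha\beta})^{\flat}$. Two applications of \eqref{eq:chain}, and the identity $\ell^{\alpha}\zeta_{\alpha}=0$, give
\begin{align*}
(\Box V)^{\flat}&=G^{\alpha\beta}\p_{\alpha}(\p_{\beta}V)^{\flat}+\ell^{\alpha}\p_{\alpha}(\p_{1}V)^{\flat}-\la^{-1}e\,R\\
&=\p_{\alpha}K^{\alpha}-(\p_{\alpha}G^{\alpha\beta})(\p_{\beta}V)^{\flat}-(\p_{\alpha}\ell^{\alpha})(\p_{1}V)^{\flat}-\la^{-1}e\,R,
\end{align*}
where $R:=G^{0\beta}(\p_{1}\p_{\beta}V)^{\flat}+\ell^{0}(\p_{1}^{2}V)^{\flat}$. We have $\p_{\alpha}\ell^{\alpha}=\mathcal{D}\ell^{0}+\ell^{0}\p_{A}k^{A}$. By \eqref{eq:Hq}, the second derivatives of $\psi$ occur in $\ell^{0}\p_{A}k^{A}$ only through $-\Delta_{h}\psi$, which we replace using the definition of $e$. Together with \eqref{eq:chain} and \eqref{eq:DW}, this shows that $(\Box V)^{\flat}-\p_{\alpha}K^{\alpha}$ is a finite sum of terms of the four forms
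\[
\Phi(W)(\p G\,\p V)^{\flat},\quad\Phi(W)eF^{\flat},\quad\la^{-1}\Phi(W)e(\p G)^{\flat}F^{\flat},\quad\la^{-1}\Phi(W)(\p_{A}e)F^{\flat}.
\]
Here $F$ has frequencies $\eqsim\la$ and $\|F(t)\|_{\B^{0}_{w_{t}}}\lesssim M$.

We estimate these using \eqref{eq:pairing}. In the first term we replace $\Phi(W)$ by its value $c(t)$ on the ray. The error is $O(|I|M)$, because $\chi(\Phi(W)-c)(\p G)^{\flat}$ is $O(\ka^{-1})$ in $\E^{r}$, by \eqref{eq:freeze}. The second term contributes $O(|I|^{1/2}M)$, by \eqref{eq:surface2}, and the third contributes $O(|I|M)$. In the fourth we integrate by parts in $y$. If the derivative falls on $F^{\flat}$, we obtain a term of the second form. Otherwise we use that $\la^{-1}e\,\p_{A}(\chi\Phi(W))$ is $O(\ka^{-1})$ in $\E^{r}$.

Integrating $\chi\p_{\alpha}K^{\alpha}$ by parts produces the boundary terms in the statement, and it remains to bound $\ka^{d}\iint K^{\alpha}\p_{\alpha}\chi\ud y\ud t$. By \eqref{eq:chain},
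\[
K^{\alpha}=(2\ell^{\alpha}-\la^{-1}e\,G^{\alpha0})(\p_{1}V)^{\flat}+G^{\alpha\beta}\p_{\beta}V^{\flat}.
\]
By \eqref{eq:freeze}, $\ell^{\alpha}\p_{\alpha}\chi=\ell^{0}(k-\dot\gamma)\cdot\nabla\chi$ is $O(1)$ in $\E^{r+1}$. Also, $\la^{-1}e\,G^{\alpha0}\p_{\alpha}\chi$ is $O(\ka^{-1})$ in $\E^{r}$. So the first part of $K^{\alpha}$ contributes $O(|I|M)$. For the same reasons, after expanding $\p_{\beta}V^{\flat}$ by \eqref{eq:chain}, we may replace $G^{\alpha\beta}$ in the second part by its value $G_{\gamma}^{\alpha\beta}(t)$ on the ray, which is a Lipschitz function of $t$. We then integrate by parts once more. We have $\|V\|_{\B^{0}_{w_{t}}}\lesssim M/\la$ and
\[
\|G_{\gamma}^{\alpha0}\p_{\alpha}\chi\|_{\E^{r+1}}\lesssim\ka,\qquad\|\p_{\beta}(G_{\gamma}^{\alpha\beta}\p_{\alpha}\chi)\|_{\E^{r+1}}\lesssim\la+\ka|\ddot\gamma|.
\]
Hence this last contribution is $O((|I|+\ka^{-1})M)$.
\end{proof}

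\section{Products of waves}\label{sec:products}

In Lemma \ref{lem:products}, the product of two elements of $\B^{\sigma}$ loses half a derivative. We now show that for derivatives of waves this loss disappears after integration in time. A \emph{piece of frequency $\mu$} is a function $m(D)P_{\mu}\p_{\alpha}v$, where $v$ is a wave and $|\nabla^{k}m|\lesssim\mu^{-k}$ for all $k\geq0$.

\begin{proposition}\label{prop:bilinear}
Let $a$ and $b$ be pieces of frequencies $\mu\leq\mu'$, let $\la'\eqsim\la$ be dyadic, and let $c$ be admissible. Then
\[
\Big|\int_{0}^{T}c\,\lb(P_{\la'}(ab))^{\flat}\rb\ud t\Big|\lesssim\mathcal{A}:=\eta^{2}\mu^{-\veps}(\mu'/\la)^{1/2}(\mu')^{-\sigma}.
\]
The left-hand side vanishes unless $\max(\la,\mu)\eqsim\mu'$.
\end{proposition}
\begin{proof}
We may assume that $\max(\la,\mu)\eqsim\mu'$, and to simplify the notation we take $\la'=\la$.

\subsubsection{Reduction to constant coefficients}
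It suffices to show that
\begin{equation}\label{eq:short}
\Big|\int_{I}\lb(P_{\la}(ab))^{\flat}\rb\ud t\Big|\lesssim\ka^{-1}\mathcal{A}
\end{equation}
for every $I=[t_{1},t_{2}]\subseteq[0,T]$ with $|I|\leq\ka^{-1}$. Indeed, the integral over any subinterval of $[0,T]$ is then $O(\mathcal{A})$, and $c$ can be inserted by an integration by parts.

Let $g_{0}:=g(U(t_{1},x(t_{1})))$, $\Box_{0}:=g_{0}^{\alpha\beta}\p_{\alpha}\p_{\beta}$ and $w:=w_{t_{1}}$. For $t\in I$ we have $w_{t}\eqsim w$ and $|g(U)-g_{0}|\lesssim w/\ka$. Let $V$ solve $\Box_{0}V=P_{\la}(ab)$ with zero Cauchy data at $t_{1}$, and let $M$ be as in Proposition \ref{prop:transport}. On $I$, the function $\chi(G^{\flat}-g_{0})$ is $O(\ka^{-1})$ in $\E^{r+1}$, and $\Box-\Box_{0}$ does not contain $\p_{t}^{2}$. So \eqref{eq:pairing} gives
\[
|\lb((\Box-\Box_{0})V)^{\flat}\rb|+|\lb(\p G\,\p V)^{\flat}\rb|\lesssim\ka M,\qquad|\lb K^{0}\rb|\lesssim M.
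\]
By Proposition \ref{prop:transport}, the left-hand side of \eqref{eq:short} is $O(M)$. Thus it suffices to show that $M\lesssim\ka^{-1}\mathcal{A}$.

Fix $\w\in\Theta_{\la}$, and split $a=\sum a_{\w_{1}}$ and $b=\sum b_{\w_{2}}$ into sectors. Let $V_{\w_{1},\w_{2}}$ solve $\Box_{0}V_{\w_{1},\w_{2}}=P_{\la,\w}(a_{\w_{1}}b_{\w_{2}})$ with zero data. We have to prove that, on $I$,
\begin{equation}\label{eq:goal}
\sum_{\w_{1}\in\Theta_{\mu}}\ \sum_{\w_{2}\text{ partner of }\w_{1}}\|\p V_{\w_{1},\w_{2}}\|_{L^{\infty}_{w}}\lesssim\ka^{-1}\mathcal{A}.
\end{equation}

Write $\Box_{0}=-(\p_{t}-i\tau_{+}(D))(\p_{t}-i\tau_{-}(D))$, where
\[
\tau_{\pm}(\xi):=g_{0}^{0i}\xi_{i}\pm|\xi|_{0},\qquad|\xi|_{0}^{2}:=(g_{0}^{0i}\xi_{i})^{2}+g_{0}^{ij}\xi_{i}\xi_{j}.
\]
For $\ka\lesssim\varrho\ll\mu$, let $R(\mu,\varrho,\w_{1})$ be a box around $\Gamma_{\mu,\w_{1}}$, at distance $\eqsim\mu$ from the origin, with length $\eqsim\mu$ in the direction $\w_{1}$ and width $\eqsim\varrho\gtrsim\mu^{1/2}$ in the others. A symbol is \emph{adapted} to a box, or to a product of two boxes, \emph{with size $C$} if all its derivatives are $O(C)$ after rescaling the box to a unit cube. After a cutoff, the kernel of such a symbol has $L^{1}$ norm $O(C)$ and decays rapidly at the scale $1/\ka$. So, on functions with spectrum in the sectors, the associated multiplier has norm $O(C)$ on $L^{\infty}$ and $L^{\infty}_{w}$, or from $L^{\infty}_{w}\times L^{\infty}$ and $L^{\infty}\times L^{\infty}_{w}$ to $L^{\infty}_{w}$. By homogeneity,
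\begin{equation}\label{eq:phase}
\tau_{\pm}(\xi)-\nabla\tau_{\pm}(\w_{1})\cdot\xi\ \text{ is adapted to }R(\mu,\varrho,\w_{1})\text{ with size }\varrho^{2}/\mu.
\end{equation}
If $\varrho^{2}/\mu\lesssim\ka$ and $|t|\leq\ka^{-1}$, it follows that $e^{it\tau_{\pm}(D)}$ is uniformly bounded in both norms on such functions. This applies in particular to $R(\la,\ka,\w)$.

\subsubsection{Sectors with few partners}
Let $\vartheta$ and $\nu$ be associated with $\w_{1}$ as in Lemma \ref{lem:sectors}, and let $C_{0}$ be a large constant. Duhamel's formula always gives $\|\p V_{\w_{1},\w_{2}}\|_{\infty}\lesssim\ka^{-1}\eta^{2}(\mu\mu')^{-\sigma}$. If $\nu\leq C_{0}$, then $\w_{1}$ has $O(1)$ partners. So the total contribution of such $\w_{1}$ to \eqref{eq:goal} is $O(\ka^{-1}\eta^{2}\mu^{-2\veps}(\mu')^{-\sigma})$, which is acceptable.

\subsubsection{Sectors with many partners}
Now let $\nu>C_{0}$, let $\w_{2}$ be a partner of $\w_{1}$, and set
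\[
\varrho:=(\mu')^{1/2},\qquad\vartheta_{0}:=\la\vartheta/\mu'=\nu\varrho/\mu.
\]
Then $\mu\gtrsim C_{0}\varrho$, $\vartheta\gtrsim\mu^{-1/2}$ and $\varrho^{2}/\mu\lesssim\ka$. We use the boxes $R_{1}:=R(\mu,\varrho,\w_{1})$ and $R_{2}:=R(\mu',\varrho,\w_{2})$.

Let $v$ be the wave that defines $a$, and $v_{1}:=P_{\mu,\w_{1}}v$. By Lemma \ref{lem:waves},
\[
\|\Box_{0}v_{1}\|_{L^{\infty}_{w}}\lesssim\eta\mu^{-\sigma}(\mu^{1/2}+\mu/\ka)\lesssim\eta\mu^{-\sigma}\mu'/\ka.
\]
Each component of $\p v_{1}$ is a sum of multipliers of order zero applied to the two functions $(\p_{t}-i\tau_{\mp}(D))v_{1}$. Hence $a_{\w_{1}}=a^{+}+a^{-}$, with spectra in $\Gamma_{\mu,\w_{1}}$ and
\[
\|a^{\pm}\|_{\infty}\lesssim\eta\mu^{-\sigma},\qquad\|(\p_{t}-i\tau_{\pm}(D))a^{\pm}\|_{L^{1}(I;L^{\infty}_{w})}\lesssim\eta\mu^{-\sigma}\mu'/\la.
\]
The same holds for $b_{\w_{2}}$, with $(\mu')^{-\sigma}$ in place of $\mu^{-\sigma}$. Fix signs $\iota_{1},\iota_{2}$ and write $\tau_{j}:=\tau_{\iota_{j}}$. Apply the fundamental theorem of calculus on $[t_{1},t]$ to
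\[
t'\mapsto\big(e^{i(t-t')\tau_{1}(D)}a^{\iota_{1}}(t')\big)\big(e^{i(t-t')\tau_{2}(D)}b^{\iota_{2}}(t')\big).
\]
This writes $a^{\iota_{1}}b^{\iota_{2}}$ as a superposition, of total mass
\begin{equation}\label{eq:mass}
O\big(\eta^{2}(\mu\mu')^{-\sigma}\mu'/\la\big),
\end{equation}
of functions $\mathbf{1}_{t\geq t'}f_{1}f_{2}$. Here $\p_{t}f_{j}=i\tau_{j}(D)f_{j}$, the spectra lie in $\Gamma_{\mu,\w_{1}}$ and $\Gamma_{\mu',\w_{2}}$, and on $I$ one factor is $O(1)$ in $L^{\infty}$ and the other is $O(1)$ in $L^{\infty}_{w}$.

For $\xi_{j}\in R_{j}$ put $\Xi_{j}:=(\tau_{j}(\xi_{j}),\xi_{j})$ and $\mathbf{n}_{j}(\xi_{j}):=\iota_{j}\xi_{j}/|\xi_{j}|_{0}$. The $\Xi_{j}$ are null for $g_{0}$, so the symbol of $\Box_{0}$ at $\Xi_{1}+\Xi_{2}$ equals
\[
\Omega(\xi_{1},\xi_{2}):=-2g_{0}(\Xi_{1},\Xi_{2})=\iota_{1}\iota_{2}|\xi_{1}|_{0}|\xi_{2}|_{0}\,|\mathbf{n}_{1}(\xi_{1})-\mathbf{n}_{2}(\xi_{2})|_{0}^{2}.
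\]
Let $\theta:=|\mathbf{n}_{1}(\w_{1})-\mathbf{n}_{2}(\w_{2})|_{0}$. By Lemma \ref{lem:sectors}, $\theta\gtrsim|\w_{1}\wedge\w_{2}|\gtrsim\vartheta_{0}$. The function $\mathbf{n}_{j}-\mathbf{n}_{j}(\w_{j})$ is adapted to $R_{j}$ with size $\varrho/\mu\leq\vartheta_{0}/C_{0}$. So, for $C_{0}$ large, $1/\Omega$ is adapted to $R_{1}\times R_{2}$ with size $(\mu\mu'\theta^{2})^{-1}$. Moreover, $|\nabla\tau_{1}(\w_{1})-\nabla\tau_{2}(\w_{2})|\lesssim\theta$, and therefore \eqref{eq:phase} shows that
\[
\tau_{1}(\xi_{1})+\tau_{2}(\xi_{2})-\nabla\tau_{1}(\w_{1})\cdot(\xi_{1}+\xi_{2})
\]
is adapted with size $\ka+\mu'\theta$. Let $Y$ be the result of applying the bilinear multiplier $1/\Omega$ to $(f_{1},f_{2})$. Then $\Box_{0}Y=f_{1}f_{2}$, and since $\mu'\vartheta_{0}\leq\la$ we obtain
\[
\|\p P_{\la,\w}Y\|_{L^{\infty}_{w}}\lesssim\frac{\la+\mu'\theta}{\mu\mu'\theta^{2}}\lesssim\frac{\la}{\mu\mu'\vartheta_{0}^{2}}.
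\]
The solution of $\Box_{0}Y'=P_{\la,\w}(f_{1}f_{2})$ with zero data at $t'$ differs from $P_{\la,\w}Y$ by a free wave with spectrum in $\Gamma_{\la,\w}$, so it obeys the same bound.

Now multiply by \eqref{eq:mass} and by the number $O(\nu)=O(\mu\vartheta_{0}/\varrho)$ of partners. The contribution of $\w_{1}$ to \eqref{eq:goal} is at most a multiple of
\[
\eta^{2}(\mu\mu')^{-\sigma}\,\frac{\mu'}{\la}\cdot\frac{\mu\vartheta_{0}}{\varrho}\cdot\frac{\la}{\mu\mu'\vartheta_{0}^{2}}=\eta^{2}(\mu\mu')^{-\sigma}\,\frac{(\mu')^{1/2}}{\la\vartheta}.
\]
Finally, the sum of $\vartheta^{-1}$ over all $\w_{1}\in\Theta_{\mu}$ with $\vartheta\gtrsim\mu^{-1/2}$ is $O(\mu^{d/2}\log(2\mu))$. This proves \eqref{eq:goal}.
\end{proof}

\section{Well-posedness}\label{sec:main}

We first combine the previous two sections into an a priori estimate.

\begin{proposition}\label{prop:apriori}
Let $g$ and $Q$ be as in Section \ref{subsec:smooth}. There exist $T_{0},\eta_{0}>0$ and $C\geq1$ such that the following holds. If $T\leq T_{0}$ and $U\in C^{\infty}_{b}([0,T]\times\Rn)$ solves \eqref{eq:U} with $\sup_{t}\|\p U(t)\|_{\B^{\sigma}}\leq\eta_{0}$, then
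\[
\sup_{0\leq t\leq T}\|\p U(t)\|_{\B^{\sigma}}\leq C\|\p U(0)\|_{\B^{\sigma}}.
\]
\end{proposition}
\begin{proof}
We will show that \eqref{eq:small} implies, for every $\la$ and with a constant independent of $T_{0}$,
\begin{equation}\label{eq:claim}
\la^{\sigma}\|\p U(0)\|_{\la}\lesssim\mathcal{R}:=\|\p U(T)\|_{\B^{\sigma}}+(T_{0}^{1/4}+\eta)\eta.
\end{equation}
This suffices. Indeed, let $\eta$ be the supremum in \eqref{eq:small}. For each $t_{*}\in(0,T]$ we can apply \eqref{eq:claim} on $[0,t_{*}]$ to $U(t_{*}-t,x)$, which solves an equation of the same type. This gives $\eta\lesssim\|\p U(0)\|_{\B^{\sigma}}+(T_{0}^{1/4}+\eta_{0})\eta$, and the last term can be absorbed.

By Lemma \ref{lem:waves}, $\|\p_{t}\p U\|_{\la}\lesssim\eta\la^{1-\sigma}$. This proves \eqref{eq:claim} for $\la\leq T_{0}^{-1/2}$. So let $\la>T_{0}^{-1/2}$, which is large, and let $V$ be a component of $P_{\la}U$.

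\subsubsection{The source terms}
Since $\sigma>1/2$, the bounds in Proposition \ref{prop:bilinear} satisfy
\begin{equation}\label{eq:sum}
\sum_{\mu'\gtrsim\la}\sum_{\mu\leq\mu'}\mu^{\veps/2}\mathcal{A}\lesssim\eta^{2}\la^{-\sigma}.
\end{equation}
In particular, the terms $\int c\,\lb(\p G\,\p V)^{\flat}\rb\ud t$ in Proposition \ref{prop:transport} are $O(\eta^{2}\la^{-\sigma})$. We claim that the same is true of $\int_{0}^{T}\lb(\Box V)^{\flat}\rb\ud t$. To see this, write
\[
\Box P_{\la}U=P_{\la}\big(Q(U)(\p U,\p U)\big)-P_{\la}\big((g(U)-G)^{\alpha\beta}\p_{\alpha}\p_{\beta}U\big)-[P_{\la},G^{\alpha\beta}]\p_{\alpha}\p_{\beta}U.
\]

The first term is a sum of terms $P_{\la}(af)$, where $a=\Phi(U)$ and $f$ is a product of two components of $\p U$. By Lemma \ref{lem:products}, $\|a\|_{\B^{\sigma+1}}\lesssim1$ and $\|f\|_{\B^{\sigma-1/2}}\lesssim\eta^{2}$. Let $a':=S_{\ka}a$. By Lemma \ref{lem:products}\eqref{it:p2} and the commutator bound in the proof of Lemma \ref{lem:waves}, $P_{\la}(af)-a'P_{\la}f$ is $O(\eta^{2}\la^{-\sigma})$ in $\B^{0}$. The function $c(t):=a'(t,x(t))$ is admissible, and $\chi((a')^{\flat}-c)$ is $O(\ka^{-1})$ in $\E^{r+1}$, by Lemma \ref{lem:graphs}. Since $\|P_{\la}f\|_{\B^{0}}\lesssim\eta^{2}\ka\la^{-\sigma}$, by \eqref{eq:pairing} we may replace $P_{\la}(af)$ by $cP_{\la}f$. To this function we apply Proposition \ref{prop:bilinear} and \eqref{eq:sum}.

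The second term is a sum of terms $(\mu_{2}/\mu_{1})P_{\la}(ab)$, where $a$ and $b$ are pieces of frequencies $\mu_{1}>\Lambda$ and $\mu_{2}$. If $\mu_{2}\gg\mu_{1}$, then such a term vanishes unless $\mu_{2}\eqsim\la$, in which case $\mu_{2}/\mu_{1}\lesssim\la/\Lambda\lesssim\mu_{1}^{\veps/2}$. So \eqref{eq:sum} applies again.

In the third term only frequencies $\eqsim\la$ of $U$ contribute. In the kernel of the commutator we expand $G$ by Taylor's formula, to a high order $J$. The remainder is $O(\eta^{2}(\Lambda/\la)^{J})$ in $L^{\infty}$, which is negligible. The terms of order $j\in\{1,\ldots,J\}$ are sums over $\mu\leq\Lambda$ of expressions $(\mu/\la)^{j-1}ab$, with $a$ and $b$ pieces of frequencies $\mu$ and $\la$. This proves the claim.

\subsubsection{Recovering the norm}
Apply Proposition \ref{prop:transport} with $I=[0,T]$ and $M\lesssim\eta\la^{-\sigma}$, and estimate $\lb K^{0}\rb(T)$ by \eqref{eq:pairing}. This gives $|\lb K^{0}\rb(0)|\lesssim\la^{-\sigma}\mathcal{R}$. At time $0$ the hypersurface is the hyperplane $x_{1}=0$, and there
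\[
K^{0}=-\p_{t}V+\Big(G^{01}\pm\big((G^{01})^{2}+G^{11}\big)^{1/2}\Big)\p_{1}V+G^{0A}\p_{A}V.
\]
Replacing the coefficients by their values at the origin causes an error $O(M/\ka)$, by \eqref{eq:freeze}. An integration by parts shows that $\lb(\p_{A}V)^{\flat}\rb(0)=O(M/\ka)$. We are free to choose either sign in the definition of $H$, and combining the two resulting estimates yields
\[
\Big|\ka^{d}\int\chi_{0}(\ka y)\,\p V(0,0,y)\ud y\Big|\lesssim\la^{-\sigma}\mathcal{R}.
\]
Our assumptions are invariant under rigid motions of $\Rn$, so this bound holds for every disc of radius $1/\ka$ in every hyperplane. Finally, $P_{\la,\w}\p U$ is the convolution of $P_{\la}\p U$ with a kernel of the form \eqref{eq:kernel}. By a partition of unity in $y$, it is a superposition of such disc averages with bounded total mass. This proves \eqref{eq:claim}.
\end{proof}

We can now prove our main result. By \eqref{eq:emb}, it contains Theorem \ref{thm:intro}.

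\begin{theorem}\label{thm:main}
Let $s>(n+3)/2$ and $M>0$. Then there exist $T,M'>0$ such that, whenever $\|u_{0}\|_{\B^{s}}+\|u_{1}\|_{\B^{s-1}}\leq M$, equation \eqref{eq:main} has a unique solution $u\in C^{2}_{b}([-T,T]\times\Rn)$, and
\begin{equation}\label{eq:final}
\sup_{|t|\leq T}\big(\|u(t)\|_{\B^{s}}+\|\p_{t}u(t)\|_{\B^{s-1}}\big)\leq M'.
\end{equation}
For $(n+3)/2<s'<s$, the map $(u_{0},u_{1})\mapsto(u,\p_{t}u)$ is uniformly continuous on this set of data, from $\B^{s'}\times\B^{s'-1}$ to $C([-T,T];\B^{s'}\times\B^{s'-1})$.
\end{theorem}
\begin{proof}
Set $\sigma:=s-2>d/2$. It suffices to consider $t\geq0$. We modify $g$ and $F$ outside a large ball, depending on $M$, so that they lie in $C^{\infty}_{b}$ and $g$ takes values in a compact subset of $\G$. The solutions below have bounded second derivatives, so for small $T$ they do not notice this modification.

First let the data be in $C^{\infty}_{b}$. By the classical theory, in its uniformly local form (see \cite[Section 6.4]{Hormander} and \cite{Kato}), there is a local $C^{\infty}_{b}$ solution, and it persists as long as its derivatives of order at most two are bounded. The function $U:=(t,u,\p u)$ solves a system of the form \eqref{eq:U}. Indeed, differentiating \eqref{eq:main} shows that $\Box_{g}U$ is a polynomial of degree two in $\p U$, with coefficients depending on $U$, and one makes this polynomial homogeneous using the component $\p_{t}t=1$ of $\p U$. By Lemma \ref{lem:products}\eqref{it:p3} and the equation, $\|\p U(0)\|_{\B^{\sigma}}\leq M_{1}$, where $M_{1}$ depends only on $M$.

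The system \eqref{eq:U} is invariant under $U\mapsto U_{\rho}:=U(\rho\,\cdot)$. By \eqref{eq:dilation}, we can choose $\rho$, depending only on $M_{1}$, such that $\|\p U_{\rho}(0)\|_{\B^{\sigma}}\leq\eta_{0}/(2C)$. Proposition \ref{prop:apriori} and a continuity argument show that $U_{\rho}$ exists on $[0,T_{0}]$ and satisfies $\|\p U_{\rho}(t)\|_{\B^{\sigma}}\leq\eta_{0}$ there. Scaling back gives \eqref{eq:final} for smooth data, with $T$ and $M'$ depending only on $M$.

If $u$ and $u'$ are two $C^{2}_{b}$ solutions, then $v:=u-u'$ satisfies $|g^{\alpha\beta}(u,\p u)\p_{\alpha}\p_{\beta}v|\lesssim|v|+|\p v|$, with Lipschitz coefficients. The energy inequality on truncated cones bounds the uniformly local $L^{2}$ norm of $(v,\p v)(t)$ by a multiple of its value at $t=0$. This proves uniqueness. By Bernstein's inequality this norm controls the $\B^{-n/2}$ norm, and interpolation with \eqref{eq:final} gives the continuity statement.

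For general data we apply all this to $(S_{\mu}u_{0},S_{\mu}u_{1})$. These pairs are bounded in $\B^{s}\times\B^{s-1}$ and converge in $\B^{s'}\times\B^{s'-1}$. By \eqref{eq:emb} and the equation, the corresponding solutions converge in $C^{2}_{b}$, and \eqref{eq:final} passes to the limit.
\end{proof}

\begin{remark}\label{rem:sharp}
For fixed $t\neq0$ and large $\mu$, the kernel of $\cos(t\sqrt{-\Delta})P_{\mu}$ has $L^{1}$ norm $\eqsim\mu^{d/2}$, by stationary phase (cf.~\cite{Miyachi}). So $\cos(t\sqrt{-\Delta})$ does not map $C^{s}_{*}$ to $C^{s'}_{*}$ if $s'>s-d/2$. By the uniform boundedness principle and Baire's theorem, there is a $u_{0}\in C^{s}_{*}$ such that $\cos(j^{-1}\sqrt{-\Delta})u_{0}\notin C^{s'}_{*}$ for all integers $j\geq1$. Thus the loss in Theorem \ref{thm:intro} is sharp. Taking $s'=2$ shows that Theorems \ref{thm:intro} and \ref{thm:main} fail for $s<(n+3)/2$. We do not treat the endpoint, nor solutions that are not classical.
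\end{remark}

\begin{remark}\label{rem:data}
The function $\sum_{\mu}\mu^{-s}\sum_{\w\in\Theta_{\mu}}\cos(\mu\w\cdot x)$ lies in $\B^{s}$, but not in $H^{s'}_{\mathrm{loc}}(\Rn)$ for any $s'>s-d/4$. Also, the reproducing formula in \cite[Section 2.1]{R1} and the inequalities of H\"older and Bernstein show that $\HT^{s,p}_{FIO}(\Rn)\subseteq\B^{s+d/4-n/p}$ for $1<p<\infty$. So \eqref{eq:main} has a classical solution for all data in $\HT^{s,p}_{FIO}(\Rn)\times\HT^{s-1,p}_{FIO}(\Rn)$ if $s>\frac{n+7}{4}+\frac np$. We do not claim that this exponent is optimal for finite $p$.
\end{remark}

We conclude with a linear consequence. For $s$ close to $(n+3)/2$, the coefficients in the following statement are barely better than $C^{1}$.

\begin{corollary}\label{cor:Lp}
Let $u$ be as in Theorem \ref{thm:main}, let $2\leq p\leq\infty$, and set $s_{p}:=1+(1-\frac2p)(s-2)$. For small $|t|$, the solution operator $(v,\p_{t}v)(0)\mapsto(v,\p_{t}v)(t)$ of the equation $g^{\alpha\beta}(u,\p u)\p_{\alpha}\p_{\beta}v=0$ is bounded between the Besov spaces
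\[
B^{s_{p}}_{p,p}\times B^{s_{p}-1}_{p,p}\to B^{s_{p}-2s(p)}_{p,p}\times B^{s_{p}-1-2s(p)}_{p,p}.
\]
\end{corollary}
\begin{proof}
The coefficients are Lipschitz, so solutions of locally finite energy exist and are unique, and the case $p=2$ is the energy inequality. For $p=\infty$, normalize the data of $v$ in $C^{s-1}_{*}\times C^{s-2}_{*}$, smooth them along with those of $u$, and append $v$ to the vector $U$ in the proof of Theorem \ref{thm:main}. The approximations of $(v,\p_{t}v)$ are then bounded in $\B^{s-1}\times\B^{s-2}$ on a fixed time interval. A subsequence converges to the solution, and \eqref{eq:emb} gives the required bound. The general case follows by real interpolation \cite[Theorem 6.4.5]{BL}.
\end{proof}

\end{document}
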